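\documentclass{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}
\newtheorem{cor}[theo]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[theo]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\Diff}{\mathrm{Diff}}
\newcommand{\Homeo}{\mathrm{Homeo}}
\newcommand{\Top}{\mathrm{Top}}
\newcommand{\Pin}{\mathrm{Pin}}
\newcommand{\Spin}{\mathrm{Spin}}
\newcommand{\SP}{\mathrm{Sp}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\OO}{\mathrm{O}}
\newcommand{\GG}{\mathrm{G}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\ind}{\operatorname{ind}}
\newcommand{\Mfs}{\mathcal{M}^{fs}}
\newcommand{\rKO}{\widetilde{KO}}
\newcommand{\calW}{\mathcal{W}}

\title[Families of nonpositively curved 4-manifolds]{Constraints on families of nonpositively curved 4-manifolds from monopoles on the 4-sphere}
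\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Outside dimension four, a smooth structure on a family of manifolds amounts to a vector bundle structure on its vertical tangent microbundle.
We prove that this fails, in infinitely many degrees, for every closed oriented hyperbolic $4$-manifold, and more generally for every closed oriented nonpositively curved $4$-manifold which is not a mod $2$ homology $\CP^2$.
The obstruction comes from a constraint on smooth families which requires no hypothesis on $b_+$.
We obtain it by moving the family to the universal cover and applying Seiberg--Witten theory to a bundle of $4$-spheres.
\end{abstract}

\maketitle

\section{Introduction}

Kato, Konno and Nakamura~\cite{KKN} and Baraglia~\cite{B} used the Seiberg--Witten equations for families to show that $\Diff(X)\to\Homeo(X)$ is not a weak homotopy equivalence for many simply-connected $4$-manifolds $X$.
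Konno and Nakamura~\cite{KN} extended this to connected sums with copies of $S^1\times Y$ and $S^2\times\Sigma$, by means of the $\Pin^-(2)$-monopole equations.
Lin and Xie~\cite{LX} then proved it for all compact orientable $4$-manifolds, by configuration space integrals.
These results concern different steps of the factorization
\[
B\Diff(X)\longrightarrow \Mfs(X)\longrightarrow B\Homeo(X)
\]
through the formally smooth moduli space \cite{KK,LX}.
The invariants of Lin and Xie see only the second map.
The first map is a weak equivalence onto a path component whenever $\dim X\neq4$, by smoothing theory \cite{BL,KS}, so it measures what is special to dimension four (see the survey \cite{K}).

To see the first map by gauge theory, one has so far needed either non-vanishing invariants or control of the bundle $H^+$ of self-dual harmonic forms.
A hyperbolic $4$-manifold offers neither.
Its Seiberg--Witten invariants conjecturally vanish \cite{Le}, and its $b_+$ can be arbitrarily large.
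The twisted coefficients $\ell$ of \cite{KN} do not help, since $b_+^{\ell}\geq\chi/2$.
To our knowledge, smoothing theory was not known to fail for any closed hyperbolic $4$-manifold.
We show that it fails for all oriented ones.
Write $P^n=S^{n-1}\cup_2e^n$ for the mod $2$ Moore space.

\begin{theo}\label{main1}
Let $X$ be a closed, connected, oriented, smooth $4$-manifold which admits a metric of nonpositive sectional curvature.
Let $j\in\{0,1,2\}$, and assume the following:
\begin{itemize}
\item if $j=0$, then $X$ is spin;
\item if $j=1$, then $H_1(X;\Z_2)\neq0$;
\item if $j=2$, then some class in $H_2(X;\Z)$ has even square and non-zero mod $2$ reduction.
\end{itemize}
Then for every $k\geq2$ there exists a non-smoothable formally smooth family
\[
X\to E\to P^{8k+j}.
\]
\end{theo}

Here a {\it smooth family} is a fiber bundle with structure group $\Diff(X)$.
A {\it formally smooth family} is a $\Homeo(X)$-bundle $E\to B$ together with a vector bundle $\xi\to E$ and a microbundle isomorphism $\theta$ from $\xi$ to the vertical tangent microbundle of $E$.
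These are the objects classified by $\Mfs(X)$.
A fiberwise homeomorphism $h$ induces an isomorphism $dh$ of vertical tangent microbundles.
We call $(E,\xi,\theta)$ {\it smoothable} if there are a smooth family $E'\to B$, a fiberwise homeomorphism $h\colon E'\to E$, and a linear isomorphism $\lambda\colon T_vE'\to\xi$ covering $h$, such that $\theta\circ\lambda$ is homotopic to $dh$ through microbundle isomorphisms.
This is the case if the classifying map lifts to $B\Diff(X)$ up to homotopy.

One of the three assumptions holds unless $H_*(X;\Z_2)\cong H_*(\CP^2;\Z_2)$, and we obtain:

\begin{cor}\label{cor1}
Let $X$ be a closed, connected, oriented, smooth $4$-manifold which admits a metric of nonpositive sectional curvature and does not have the mod $2$ homology of $\CP^2$.
For example, $X$ may be any closed oriented hyperbolic $4$-manifold.
Then the homotopy fiber of
\[
B\Diff(X)\to\Mfs(X)
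\]
has non-trivial homotopy groups in infinitely many degrees.

More precisely, there is $j\in\{0,1,2\}$ such that, for every $k\geq2$, the map
\[
\pi_i(B\Diff(X))\to\pi_i(\Mfs(X))
\]
fails to be an isomorphism for $i=8k+j-1$ or for $i=8k+j$.
\end{cor}

\begin{rem}
We compare these statements with earlier ones, and record their limits.
\begin{enumerate}
\item The families in \cite{KKN,B,KN} are built from homeomorphisms of simply-connected summands of the fiber. Our fibers are aspherical. Our families are topologically trivial, and it is their formal smooth structure which cannot be realized.
\item Exotic smooth structures are known on certain aspherical $4$-manifolds obtained by the reflection group trick \cite{DHHRS}. Corollary~\ref{cor1} applies to $X$ as given, with no stabilization or passage to a finite cover, but it does not produce an exotic smooth structure on $X$.
\item The proof does not decide whether injectivity or surjectivity fails. It leaves open the non-orientable case and the case of a mod $2$ homology $\CP^2$.
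\end{enumerate}
\end{rem}

The constraint behind Theorem~\ref{main1} is Theorem~\ref{constraint} below.
For spin manifolds it has a consequence which does not mention homeomorphisms:

\begin{theo}\label{main2}
Let $X$ be a closed, connected, spin $4$-manifold which admits a metric of nonpositive sectional curvature.
Let $B$ be the $9$-fold suspension of a pointed finite complex, and let $X\to E\to B$ be a smooth family with a spin structure on $T_vE$.
Then the index of the family of Dirac operators is constant:
\[
\ind(E)\in KSp(pt)\subset KSp(B).
\]
\end{theo}

\begin{cor}\label{cor2}
Let $X$ be as in Theorem~\ref{main2}, let $n\geq9$, and let $\Sigma$ be a homotopy $(n+4)$-sphere with non-zero $\alpha$-invariant.
Then $(X\times S^n)\#\Sigma$ is not the total space of a smooth fiber bundle over $S^n$ with fiber $X$.
\end{cor}

In contrast, for every closed fiber of dimension at least $6$ such bundles exist for infinitely many $n$, by Crowley, Schick and Steimle~\cite[Theorem~1.1]{CSS}.

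We never solve the monopole equations on $X$.
Given diffeomorphisms $\varphi_s$ of $X$, we lift them to the universal cover $\tilde X\cong\R^4$ and let the parameter $s$ depend very slowly on the point.
The maps $y\mapsto\tilde\varphi_{s(y)}(y)$ are compactly supported diffeomorphisms of $\R^4$, so they define a bundle of $4$-spheres, where $b_+=0$.
The Dirac index of that bundle recovers the $KO$-orientation of the vertical tangent bundle of the original family.

Several ingredients have predecessors.
Contracting maps from the universal cover go back to Gromov and Lawson~\cite{GL}.
Nonpositive curvature was used to compare topological tangent bundles in \cite{FW,BFJ}, and the exchange of loop coordinates for Euclidean directions is familiar from bounded topology \cite{WW}.
Our argument for bundles of $4$-spheres is a $KO$-theoretic version of the Euler class method of Furuta~\cite{F} and Baraglia~\cite{B}.
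That the $\Pin(2)$-equivariant monopole map carries information about $\Diff(S^4)$ was recently shown, in a different way, by Kang, Park and Taniguchi~\cite{KPT}.
Finally, we construct the formal families by applying Adams periodicity to the Kirby--Siebenmann class.
This is modeled on the use of Toda brackets in $\mathrm{PL}(6)$ in \cite{CSS}.

In Section~\ref{sec:prelim} we review $KO$-orientations and the monopole map for families.
In Section~\ref{sec:constraints} we derive the constraints, first for $S^4$ and then for nonpositively curved fibers.
In Section~\ref{sec:proofs} we construct formally smooth families which violate them, and prove the results stated above.

\section{$KO$-orientations and monopole maps for families}\label{sec:prelim}

All base spaces are finite CW complexes.
For a vector bundle $V\to Y$, let $S^V\to Y$ be its fiberwise one-point compactification.
We usually denote a pullback of $V$ by the same letter.
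If $V$ is spin of rank $r$, it has a Thom class $U_V\in KO^r_c(V)$ \cite{ABS}, where the subscript means compact supports.

A smooth family $p\colon E\to Y$ of $d$-manifolds without boundary, with a spin structure on $T_vE$, has a Gysin map $p_!\colon KO_c^*(E)\to KO^{*-d}(Y)$.
Gysin maps are functorial and commute with base change.
For the projection of a spin vector bundle, the Gysin map is the inverse of the Thom isomorphism.
If the fibers are closed and $d=4$, the Dirac operators are $\HH$-linear, and the index theorem \cite{AS} gives
\begin{equation}\label{eq:index}
\ind(E)=p_!(1)\in KO^{-4}(Y)\cong KSp(Y).
\end{equation}

Next we recall the classical $e$-invariant (see \cite[Chapter~5]{MM}).
Let $\xi$ and $\eta$ be vector bundles over $Y$, and let $\theta\colon S^\xi\to S^\eta$ be a fiber homotopy equivalence preserving the points at infinity.
Choose $\zeta$ such that $\eta\oplus\zeta$ is spin.
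Orientations and spin structures depend only on the underlying spherical fibration, so $\theta$ induces a spin structure on $\xi\oplus\zeta$.
Define a unit $e(\theta)\in KO(Y)$ by
\[
(\theta\wedge\id)^*U_{\eta\oplus\zeta}=e(\theta)\,U_{\xi\oplus\zeta}.
\]
It is independent of the choices, natural, and homotopy invariant.
It is multiplicative under composition and direct sum, and equals $1$ if $\theta$ is linear.
For trivial $\eta$ it defines a map $e\colon\GG/\OO\to B\OO$, and $\mathrm{ch}(e(\theta)\otimes\C)=\hat A(\xi)^{\pm1}$.
A microbundle isomorphism between vector bundles induces a fiber homotopy equivalence, so it too has an $e$-invariant.

Finally, let $S^4\to E\to Y$ be a smooth family with a spin structure on $T_vE$, and choose fiberwise metrics.
On each fiber the Seiberg--Witten monopole map is
\begin{gather*}
(\ker d^*\subset i\Omega^1)\oplus\Gamma(S^+)\to i\Omega^+\oplus\Gamma(S^-),\\
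(a,\phi)\mapsto(d^+a-q(\phi),\,D_{A_0+a}\phi),
\end{gather*}
where $A_0$ is the spin connection.
It is equivariant for $\Pin(2)=S^1\cup jS^1\subset\SP(1)$.
Let $\tilde\R$ be the sign representation of $\Pin(2)/S^1$.
Finite-dimensional approximation \cite{F,BF,Sz,BK,B} gives a fiberwise, proper, $\Pin(2)$-equivariant map
\[
f\colon V_0\oplus V_1\to W_0\oplus W_1
\]
between vector bundles over $Y$, with the following properties:
\begin{itemize}
\item $\Pin(2)$ acts on $V_0$ and $W_0$ through the sign representation.
\item $V_1$ and $W_1$ are quaternionic bundles, on which $\Pin(2)$ acts by scalars.
\item $f$ restricts to a linear isomorphism $V_0\to W_0$, because $b_1(S^4)=b_+(S^4)=0$.
\item $\ind(E)=[V_1]-[W_1]$, and this class has rank $-\sigma(S^4)/16=0$.
\end{itemize}

\section{Constraints from monopoles on the $4$-sphere}\label{sec:constraints}

We begin with bundles of $4$-spheres.
The classes which we shall need to detect have trivial complexification, so it is essential to work with the quaternionic index.

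\begin{theo}\label{sphere}
If $S^4\to E\to Y$ is a smooth family with a spin structure on $T_vE$, then $\ind(E)=0$ in $KSp(Y)$.
\end{theo}

\begin{proof}
Let $G=\Pin(2)$ and take $f$ as above.
After adding identity maps, we may assume that $V_0=W_0=Y\times\tilde\R^{8l}$, that $f$ is the identity on $V_0$, and that $V_1$ and $W_1$ have the same even quaternionic rank $n\geq2$.
The action of the simply-connected group $\SP(n)\times\SP(1)$ on $\HH^n$ lifts to $\Spin(4n)$.
Thus all four bundles have $G$-equivariant spin structures and ranks divisible by $8$, and they have Thom classes in $KO_G$ \cite{At}.
Write $f^*U_{W_0\oplus W_1}=\alpha\, U_{V_0\oplus V_1}$ with $\alpha\in KO_G(Y)$.
Restricting to $V_0$, we obtain
\begin{equation}\label{eq:euler}
\alpha\,\gamma(V_1)=\gamma(W_1),
\end{equation}
where $\gamma$ denotes the Euler class in $KO_G(Y)$.

The irreducible real representations of $G$ are $\R$ and $\tilde\R$, which we say have weight $0$, and one representation $\rho_m$ with $S^1$-weights $\pm m$ for each $m\geq1$.
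The endomorphism algebra of $\rho_m$ is $\R$ for even $m$ and $\HH$ for odd $m$.
Since $G$ acts trivially on $Y$, the group $KO_G(Y)$ is the direct sum of its parts of weight $m\geq0$.
For $m\geq1$ this part is $KO(Y)$ if $m$ is even and $KSp(Y)$ if $m$ is odd.
We use three facts.
\begin{itemize}
\item A product of classes of weights $a$ and $b$ has weights at most $a+b$.
For $m\geq1$ the weight $m+n$ part of $\rho_m\otimes\rho_n$ is $\rho_{m+n}$, and the induced map of endomorphism algebras is an isomorphism.
So multiplication by $\rho_n$, followed by projection, is an isomorphism from the weight $m$ part to the weight $m+n$ part.
\item $\tilde\R\otimes\rho_m\cong\rho_m$.
\item For every quaternionic bundle $Q$ of rank $n$, with a sign independent of $Q$,
\begin{equation}\label{eq:expansion}
\pm\gamma(Q)=\rho_n-[Q]\rho_{n-1}+(\text{terms of weight}\leq n-2).
\end{equation}
\end{itemize}
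To see the last one, note that $\gamma(Q)$ is associated with the difference of the half-spin representations, restricted to $\SP(n)\times G$.
On the maximal torus its character is
\[
\pm\prod_{i=1}^n(t+t^{-1}-x_i-x_i^{-1}).
\]
After complexification, a part of positive weight is induced from $\SP(n)\times S^1$, so it is determined by this character.
The coefficients of $t^n$ and $t^{n-1}$ give \eqref{eq:expansion}.

If the highest weight occurring in $\alpha$ were $m\geq1$, the left-hand side of \eqref{eq:euler} would have a non-zero part of weight $m+n$, whereas the right-hand side has none.
Hence $\alpha=\alpha_0+\alpha_1\tilde\R$ with $\alpha_0,\alpha_1\in KO(Y)$.
The weight $n$ part of \eqref{eq:euler} now says that $\alpha_0+\alpha_1=1$, and the weight $n-1$ part says that $[V_1]=[W_1]$.
\end{proof}

We next pass to diffeomorphisms of $\R^4$.
Let $V\to Y$ be a Euclidean vector bundle of rank $4$.
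A {\it bounded family} over $Y$ is a family of diffeomorphisms $\varphi_y$ of the fibers $V_y$, continuous in the weak $C^\infty$ topology, such that $|\varphi_y(w)-w|$ is bounded independently of $y$ and $w$.
Its mapping torus
\[
\pi\colon\calW(\varphi)=(V\times[0,1])/\bigl((w,1)\sim(\varphi(w),0)\bigr)\longrightarrow Y\times S^1
\]
is a smooth family with fiber $\R^4$.
It is therefore isomorphic to a vector bundle, namely the pullback of $T_v\calW(\varphi)$ by any section.
The fiberwise map
\[
g\colon\calW(\varphi)\to V,\qquad g(w,t)=(1-t)w+t\varphi(w),
\]
is proper and has degree one on each fiber, so it induces a fiber homotopy equivalence.
Set
\[
e(\varphi)=e(g)\in KO(Y\times S^1).
\]
This class is natural in $Y$, and hence invariant under homotopies of bounded families.
We call a fiberwise map $F\colon\calW(\varphi)\to V$ {\it admissible} if $|F-g|$ is bounded.
The linear homotopy from $F$ to $g$ is then proper, so $e(\varphi)=e(F)$.

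\begin{lem}\label{zeroset}
Let $p\colon Y\to Z$ be a smooth family of closed spin $4$-manifolds.
Suppose that $V$ is spin, and that $V$ and $\varphi$ are smooth along the fibers of $p$.
Let $F$ be an admissible map which, on each fiber of $\calW(\varphi)\to Z\times S^1$, is a smooth section of $\pi^*V$ transverse to zero.
Then the family $F^{-1}(0)\to Z\times S^1$, with its induced spin structure, satisfies
\[
\ind(F^{-1}(0))=p_!\,e(\varphi).
\]
\end{lem}

\begin{proof}
Give $T_v\calW(\varphi)$ the spin structure induced by $F$.
By the definition of the $e$-invariant, $e(\varphi)=\pi_!F^*U_V$.
By transversality, $F^*U_V=i_!(1)$, where $i$ is the inclusion of $F^{-1}(0)$.
Thus $p_!e(\varphi)=(p\pi i)_!(1)$, and \eqref{eq:index} applies.
\end{proof}

In the next two statements, $V\to Z$ is a Euclidean spin vector bundle of rank $4$, and we consider bounded families over the total space of $p\colon S^V\to Z$.
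A point of $S^V$ is written $v$, and its image in $Z$ is suppressed.

\begin{lem}\label{compact}
Let $\psi$ be a family of diffeomorphisms of the fibers of $V\to Z$, supported in a compact subset of $V$.
Define a bounded family over $S^V$ by
\[
\Psi_v(w)=\psi(v+w)-v,\qquad \Psi_\infty=\id.
\]
Then $e(\Psi)=1$.
\end{lem}

\begin{proof}
If $w$ lies in a compact set and $v$ is near $\infty$, then $\Psi_v(w)=w$.
So $\Psi$ is smooth along the fibers of $p$.
Put $\psi_t=(1-t)\id+t\psi$.
For $v\neq\infty$ we have $g(w,v,t)=\psi_t(y)-v$, where $y=v+w$.
In the coordinates $(y,v)$ this is visibly transverse to zero.
Near $v=\infty$ the only zeros of $g$ have $w=0$, and $g=w$ around them.
The map
\[
(y,t)\mapsto(w,v,t)=(y-\psi_t(y),\,\psi_t(y),\,t)
\]
identifies $g^{-1}(0)$ with the mapping torus of $\psi$ acting on $S^V$.
This is a smooth family of $4$-spheres, so $p_!e(\Psi)=0$ by Lemma~\ref{zeroset} and Theorem~\ref{sphere}.
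Also $p_!(1)=0$, by Theorem~\ref{sphere} again.

The class $e(\Psi)-1$ vanishes on the section at infinity.
The classes with this property form the summand $KO_c(V\times S^1)$, on which $p_!$ is the inverse of the Thom isomorphism.
Hence $e(\Psi)-1=0$.
\end{proof}

The following proposition removes the assumption of compact support.

\begin{prop}\label{slow}
Let $\varphi$ be a bounded family over $S^V$, smooth along the fibers of $p$.
Assume that
\begin{enumerate}
\item $\varphi_v=\id$ for $|v|\geq1$, and
\item there is $\delta\in(0,1]$ such that, for all $v\neq\infty$ and all $c\in[0,\delta]$, the map $y\mapsto\varphi_{v+cy}(y)$ is a local diffeomorphism.
\end{enumerate}
Then $e(\varphi)=1$.
\end{prop}

\begin{proof}
Let $R$ be a bound for $|\varphi_v(w)-w|$.
Each map in (2) moves points by at most $R$.
It is thus a proper local diffeomorphism of $\R^4$, and hence a diffeomorphism.
In particular
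\[
\psi(y)=\varphi_{\delta y}(y)
\]
is a family of diffeomorphisms supported in $\{|y|\leq1/\delta\}$.
By Lemma~\ref{compact}, it suffices to connect the associated family $\Psi$ to $\varphi$ through bounded families over $S^V$.

We concatenate three homotopies:
\begin{align*}
w&\mapsto\varphi_{\delta(v+rw)}(v+w)-v, && r\text{ from }1\text{ to }0,\\
w&\mapsto\varphi_{\delta v}(rv+w)-rv, && r\text{ from }1\text{ to }0,\\
w&\mapsto\varphi_{rv}(w), && r\text{ from }\delta\text{ to }1.
\end{align*}
In the first line, with $y=v+w$, the subscript is $\delta(1-r)v+\delta ry$, so these maps are diffeomorphisms by (2).
The maps in the other two lines are clearly diffeomorphisms.
All of them move points by at most $R$.
All of them fix $w$ when $|v|\geq|w|+1/\delta$, so they extend continuously by the identity to $v=\infty$.
The first family is $\Psi$ and the last is $\varphi$.
\end{proof}

To treat non-spin manifolds, we need to kill $w_2$ without losing information in $KO$-theory.

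\begin{lem}\label{spincover}
Let $X$ be a closed, connected, oriented $4$-manifold and let $n\geq3$.
There exist a closed manifold $Y$ and a map $Y\to X$ such that the pullback of $TX$ is spin and
$\rKO(X_+\wedge P^n)\to\rKO(Y_+\wedge P^n)$ is injective.
\end{lem}

\begin{proof}
Let $Q\to X$ be the principal $\SO(3)$-bundle of $\Lambda^+$, so that $w_2(Q)=w_2(X)$.
Put $M=\rKO_{\SP(1)}(Q_+\wedge P^n)$.
Decomposing by the action of $-1\in\SP(1)$, we see that
\[
\rKO(X_+\wedge P^n)=\rKO_{\SO(3)}(Q_+\wedge P^n)
\]
is a direct summand of $M$.

Let $z\in RO(\SP(1))$ be the Euler class of $\HH^2$, which has virtual dimension $0$.
We claim that $z$ acts nilpotently on $M$.
The identity of $P^n$ has order $4$, so $4M=0$.
The augmentation ideal $I\subset RO(\SO(3))$ acts through the nilpotent ideal $\rKO(X)\subset KO(X)$.
Write $z=z_++z_-$ according to the action of $-1$.
Then $z^2\equiv z_+^2+z_-^2$ modulo $2$, and $z_+^2+z_-^2$ is an element of $RO(\SO(3))$ of even virtual dimension.
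So $z^2$ lies in the ideal generated by $2$ and $I$, which proves the claim.

Choose $m$ with $z^mM=0$, and set $Y=Q\times_{\SP(1)}S(\HH^{2m})$.
The Gysin sequence
\[
M\xrightarrow{\ z^m\ }M\longrightarrow\rKO(Y_+\wedge P^n)
\]
gives the injectivity.
The $\SP(1)$-bundle $Q\times S(\HH^{2m})\to Y$ lifts the pullback of $Q$, so $w_2(X)$ vanishes on $Y$.
\end{proof}

For the rest of this section, $X$ is a closed, connected, oriented Riemannian $4$-manifold of nonpositive sectional curvature.
By the Cartan--Hadamard and Rauch theorems, for each point $\tilde x$ of the universal cover over $x\in X$,
\begin{equation}\label{eq:log}
\exp_{\tilde x}^{-1}\colon\tilde X\to T_xX\quad\text{is a $1$-Lipschitz diffeomorphism.}
\end{equation}
Let $A'$ be a pointed finite complex, and put
\[
A=S^8\wedge A',\qquad B=A\wedge S^1.
\]
If $X$ is not spin, we assume that $A'=P^{n-9}$ with $n\geq11$, so that $B=P^n$.

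A smooth family $X\to E\to B$ is given by a pointed clutching map $\varphi\colon A\to\Diff(X)$, and its pullback to $A\times S^1$ is the mapping torus of $\varphi$.
Since $A$ is simply-connected, $\varphi$ has a unique continuous lift $\tilde\varphi_a\in\Diff(\tilde X)$ with $\tilde\varphi_*=\id$.
These lifts commute with the deck transformations, so by compactness they move points a uniformly bounded distance.
The diffeomorphisms
\[
\hat\varphi_{x,a}=\exp_{\tilde x}^{-1}\circ\,\tilde\varphi_a\circ\exp_{\tilde x}\in\Diff(T_xX)
\]
do not depend on the choice of $\tilde x$.
By \eqref{eq:log} they form a bounded family $\hat\varphi$ over $X\times A$.

\begin{theo}\label{constraint}
We have $e(\hat\varphi)=1$ in $KO(X\times A\times S^1)$.
\end{theo}

\begin{proof}
The class $\varepsilon=e(\hat\varphi)-1$ vanishes on $X\times\{*\}\times S^1$ and on $X\times A\times\{0\}$.
It therefore lies in the summand $\rKO(X_+\wedge B)$.
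Let $Y=X$ if $X$ is spin, and otherwise take $Y\to X$ from Lemma~\ref{spincover}.
It suffices to show that $\varepsilon$ vanishes in $\rKO(Y_+\wedge B)$.

Write the clutching map as $\varphi_{s,a}$ with $s\in\R^8\cup\{\infty\}$ and $a\in A'$.
After a pointed homotopy, we may assume that $\varphi_{s,a}=\id$ for $|s|\geq1$, and that $\varphi_{s,a}(x)$ is smooth in $(s,x)$ with all derivatives continuous in $(s,a,x)$.
By compactness,
\[
C=\sup_{s,a,x}\bigl\|(d_x\varphi_{s,a})^{-1}\circ\partial_s\varphi_{s,a}(x)\bigr\|<\infty .
\]
The lifts $\tilde\varphi_{s,a}$ satisfy the same bound in the Riemannian metric of $\tilde X$.

Let $V\to Y$ be the pullback of $TX$, with a spin structure.
Since $\dim X=4$, there is a Euclidean bundle $\nu\to Y$ with an isometric trivialization $V\oplus\nu\cong Y\times\R^8$.
Put $Z=S^\nu\times A'$ and pull $V$ back to $Z$.
The resulting sphere bundle over $Z$ maps to $X\times A$ by
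\[
(S^V\times_YS^\nu)\times A'\to X\times A,\qquad (v,v',a)\mapsto\bigl(x,\,(v+v')\wedge a\bigr),
\]
where $x\in X$ is the point under $v$.
We apply Proposition~\ref{slow} to the pullback of $\hat\varphi$ by this map.

Condition (1) holds because $|v+v'|\geq|v|$.
For condition (2) we may assume $v'\neq\infty$.
Conjugating by $\exp_{\tilde x}$, we must consider the self-map of $\tilde X$ given by
\[
y\mapsto\tilde\varphi_{s(y),a}(y),\qquad s(y)=v+v'+c\exp_{\tilde x}^{-1}(y)\in\R^8.
\]
Its differential is
\[
d\tilde\varphi\circ\bigl(1+(d\tilde\varphi)^{-1}\circ\partial_s\tilde\varphi\circ ds\bigr).
\]
By \eqref{eq:log} we have $\|ds\|\leq c$, so the differential is invertible when $cC<1$.
Thus (2) holds with $\delta=1/(C+1)$.

By Proposition~\ref{slow}, $\varepsilon$ pulls back to zero under the quotient map
\[
(S^V\times_YS^\nu)\times A'\times S^1\longrightarrow Y_+\wedge S^8\wedge A'\wedge S^1=Y_+\wedge B.
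\]
This map collapses, one after another, the subspaces $\{v=\infty\}$, $\{v'=\infty\}$, $\{a=*\}$ and $\{t=0\}$.
At each stage the collapsed subspace is a retract.
So the map is injective on $\rKO$, and $\varepsilon=0$.
\end{proof}

\begin{cor}\label{homeo}
Let $X\to E\to B$ be a smooth family, and let $h\colon E\to X\times B$ be a fiberwise homeomorphism.
Then the class $e(dh)\in KO(E)$, regarded via $h$ as a class on $X\times B$, is pulled back from $X$.
\end{cor}

\begin{proof}
Composing $h$ with a fixed homeomorphism of $X$ changes $e(dh)$ by a factor pulled back from $X$.
So we may assume that $h$ is the identity over the base point, and we show that then $e(dh)=1$.
It is enough to do so on $X\times A\times S^1$, since $KO(X\times B)$ injects into $KO(X\times A\times S^1)$.

On the mapping torus, $h$ is given by homeomorphisms $h_{a,t}$ of $X$ with $h_{a,0}=h_{*,t}=\id$ and $h_{a,1}=\varphi_a$.
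Lift them to isotopies $\tilde h_{a,t}$ from $\id$ to $\tilde\varphi_a$.
These also move points a uniformly bounded distance.
Hence
\[
F=\exp_{\tilde x}^{-1}\circ\,\tilde h_{a,t}\circ\exp_{\tilde x}\colon\calW(\hat\varphi)\to TX
\]
is admissible, and $e(F)=e(\hat\varphi)=1$.
Since $F$ is a fiberwise homeomorphism, $F^{-1}(0)$ is a section, and $e(F)$ is the $e$-invariant of the germ of $F$ along that section.
The local diffeomorphisms $\exp_x\colon T_xX\to X$ identify this germ over $(x,a,t)$ with the germ of $h_{a,t}$ at $h_{a,t}^{-1}(x)$.
That family of germs is $dh$.
\end{proof}

\section{Proof of Theorems~\ref{main1} and \ref{main2}}\label{sec:proofs}

We first construct families of homeomorphisms of $\R^4$ with non-trivial $e$-invariant.
Let $\Top(4)$ be the group of homeomorphisms of $\R^4$ fixing the origin.
A map $\tau\colon Y\to\Top(4)$ is a microbundle automorphism of $Y\times\R^4$, so $e(\tau)\in KO(Y)$ is defined.
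For a pointed space $T$ and $n\geq4$, there is a natural exact sequence
\begin{equation}\label{eq:moore}
0\to\pi_n(T)\otimes\Z_2\to[P^n,T]\to\{x\in\pi_{n-1}(T):2x=0\}\to0.
\end{equation}
In particular $\rKO(P^{8k+3})\cong\rKO(P^{8k+4})\cong\Z_2$.
Let $y_k$ be the non-zero element of $\rKO(P^{8k+4})$.
Its complexification is zero, because $\pi_{8k+4}(B\OO)\to\pi_{8k+4}(B\mathrm{U})$ is multiplication by $2$.

We use the following known results.
\begin{itemize}
\item[(a)] $\pi_4(\GG/\OO)\cong\Z$. Its image has index $24$ in $\pi_4(B\OO)\cong\Z$, and index $2$ in $\pi_4(\GG/\Top)\cong\Z$ \cite{KS,MM}.
\item[(b)] The stabilization $\Top(4)/\OO(4)\to\Top/\OO$ is $5$-connected \cite[Theorem~8.7A]{FQ}.
\item[(c)] There is a map $P^{13}\to P^5$ which induces an isomorphism in complex $K$-theory. This is the map of Adams~\cite{Ad}, as desuspended by Cohen and Neisendorfer~\cite{CN}.
\end{itemize}

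\begin{lem}\label{bottom}
There exists a pointed map $\tau_0\colon P^4\to\Top(4)$ with $e(\tau_0)=1+y_0$.
\end{lem}

\begin{proof}
A generator of $\pi_4(B\OO)$ has $p_1=\pm2$ and $\mathrm{ch}_2=\pm2$.
By (a), a generator $\beta$ of $\pi_4(\GG/\OO)$ has $p_1=\pm48$, and hence $\hat A_1=\mp2$.
So $e(\beta)-1$ generates $\rKO(S^4)$.
Thus the composite of $\beta$ with the pinch map $P^4\to S^4$ has $e$-invariant $1+y_0$.
By (a) and \eqref{eq:moore}, this composite is null in $\GG/\Top$.
It therefore lifts to $\Top/\OO$, and by (b) further to $\Top(4)/\OO(4)$.

It remains to show that the resulting map $P^4\to B\OO(4)$ is null.
It is null in $B\Top(4)$, and hence in $B\GG(4)$, where $\GG(4)$ is the monoid of self-homotopy equivalences of $S^3$.
Evaluation at a point of $S^3$ splits $\pi_3(\SO(4))\to\pi_3(\GG(4))$ as
\[
\id\oplus J\colon\pi_3(S^3)\oplus\pi_3(\SO(3))\to\pi_3(S^3)\oplus\pi_6(S^3).
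\]
Here $J\colon\Z\to\Z_{12}$ is surjective, so $\id\oplus J$ is an isomorphism modulo $2$.
Since $\pi_3(B\OO(4))=0$, the sequence \eqref{eq:moore} shows that $[P^4,B\OO(4)]\to[P^4,B\GG(4)]$ is injective.
\end{proof}

Having lifted to the group $\Top(4)$, we can deloop once, and this makes (c) applicable.

\begin{lem}\label{periodic}
For every $k\geq0$ there exists a pointed map $\tau_k\colon P^{8k+4}\to\Top(4)$ with $e(\tau_k)=1+y_k$.
\end{lem}

\begin{proof}
Consider the $\R^4$-bundle over a suspension with pointed clutching map $\tau$.
By the Mayer--Vietoris sequence, the Thom class of a fiber extends to a $KO$-class of the Thom space if and only if $e(\tau)=1$.
Likewise, it extends in complex $K$-theory if and only if $e(\tau)\otimes\C=1$.
So the bundle $\eta\to P^5$ clutched by $\tau_0$ has a Thom class in $K$-theory, but none in $KO$-theory.

Composing suspensions of the map in (c), we obtain a $K$-theory isomorphism $a\colon P^{8k+5}\to P^5$.
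By the Thom isomorphism, the map of Thom spaces $\mathrm{Th}(a^*\eta)\to\mathrm{Th}(\eta)$ is a $K$-theory isomorphism.
A finite complex with trivial reduced $K$-theory has trivial reduced $KO$-theory: by the Bott sequence, the nilpotent generator of $KO^{-1}(pt)$ acts on it invertibly.
So the map of Thom spaces is also a $KO$-theory isomorphism.
It is the identity on the fiber over the base point, and therefore $a^*\eta$ has no Thom class in $KO$-theory.
Take $\tau_k$ to be the clutching map of $a^*\eta$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main1}]
Set $n=8k+j$ and $c=4-j$.
Choose a closed, connected, oriented, $j$-dimensional submanifold $M\subset X$ with $[M]\neq0$ in $H_j(X;\Z_2)$.
If $j=2$, choose it to have even self-intersection.
Let $N$ be a closed tubular neighborhood of $M$, and $\nu_M$ the normal bundle.
The oriented bundles $TX|_M$ and $\nu_M\oplus\R$ have rank at least $3$ and vanishing $w_2$.
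As $\dim M\leq2$, both are trivial.
Collapsing gives a map
\[
u\colon X_+\wedge S^1\to(N/\partial N)\wedge S^1\cong M_+\wedge S^{c+1}\to S^{c+1},
\]
which pulls the mod $2$ generator back to the suspension of the Poincar\'e dual of $[M]$.
Consider the composite
\[
\tau\colon X\times P^n\to X_+\wedge S^1\wedge P^{n-1}\xrightarrow{u\wedge\id}S^{c+1}\wedge P^{n-1}=P^{8k+4}\xrightarrow{\tau_k}\Top(4).
\]
It takes the value $\id$ outside $\mathrm{int}(N)\times P^n$ and on $X\times\{*\}$.
Using a trivialization of $TX|_N$, we let $\tau$ act on $TX\times P^n$ over $N\times P^n$, and we extend by the identity.
This gives a microbundle automorphism $\theta$ of $TX\times P^n$.
Our formally smooth family is
\[
(E,\xi,\theta)=(X\times P^n,\ TX\times P^n,\ \theta).
\]

On $TX\oplus\R^4$, the automorphisms $\theta\oplus\id$ and $\id\oplus\tau$ are homotopic: over $N$, conjugate by a path of rotations of $\R^4\oplus\R^4$ which exchanges the two summands.
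Therefore
\[
e(\theta)=e(\tau)=1+(u\wedge\id)^*y_k.
\]
We claim that
\begin{equation}\label{eq:nonzero}
(u\wedge\id)^*y_k\neq0\quad\text{in }\rKO(X_+\wedge P^n).
\end{equation}

First, let $j=0$.
Then $X$ is spin, and $u$ is the suspension of a map $X_+\to S^4$ of degree $\pm1$.
The Gysin map of $X$ sends $(u\wedge\id)^*y_k$ to the desuspension of $y_k$, which proves \eqref{eq:nonzero}.

Next, let $j=1$ or $2$.
Consider the Atiyah--Hirzebruch spectral sequence of $X$ for the cohomology theory $\mathcal K^q(-)=\rKO{}^q((-)_+\wedge P^n)$.
We have $\mathcal K^{-c}(pt)=\Z_2\,y_k$.
Our class lies in filtration $c$, and it is represented in $E_2^{c,-c}=H^c(X;\Z_2)$ by the Poincar\'e dual of $[M]$, which is non-zero.
So it suffices to see that no non-zero differential arrives at $E^{c,-c}$.
The differentials leaving the column $E^{0,*}$ vanish, since a point is a retract of $X$.
This settles the case $c=2$.
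For $c=3$ there remains
\[
d_2\colon H^1(X;\mathcal K^{-2}(pt))\to H^3(X;\mathcal K^{-3}(pt)).
\]
Both coefficient groups are $\Z_2$, and $d_2$ is a stable cohomology operation of degree $2$.
It is thus a multiple of $Sq^2$, and it vanishes on $H^1$.
This proves \eqref{eq:nonzero}.

Suppose now that $(E,\xi,\theta)$ were smoothable, by $h\colon E'\to X\times P^n$ and $\lambda$.
As $\lambda$ is linear, $e(dh)=e(\theta)$ on $X\times P^n$.
Since $n\geq11$, Corollary~\ref{homeo} says that this class is pulled back from $X$.
It restricts to $1$ on $X\times\{*\}$, so it equals $1$.
This contradicts \eqref{eq:nonzero}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor1}]
We check that one of the assumptions of Theorem~\ref{main1} holds.
If $H_1(X;\Z_2)\neq0$, take $j=1$.
Otherwise $H_2(X;\Z)\to H_2(X;\Z_2)$ is surjective.
If $\dim H_2(X;\Z_2)\geq2$, the linear form $x\mapsto x\cdot x$ on $H_2(X;\Z_2)$ has non-zero kernel, and we take $j=2$.
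If $H_2(X;\Z_2)=0$, then $X$ is spin, and we take $j=0$.
The remaining case is the excluded one.
There $b_2(X)=1$, which is impossible for a hyperbolic manifold because its signature is zero.

The family constructed above is standard over the base point.
It is thus classified by a pointed map $P^n\to\Mfs(X)$, with $n=8k+j$, which does not lift to $B\Diff(X)$.
By \eqref{eq:moore} and the five lemma, $B\Diff(X)\to\Mfs(X)$ cannot induce isomorphisms on both $\pi_{n-1}$ and $\pi_n$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main2}]
We use the notation of Theorem~\ref{constraint}, and give $X$ the spin structure of the fiber over the base point.
Let $\tilde f_{a,t}(y)$ be the point at time $t\in[0,1]$ on the geodesic in $\tilde X$ from $y$ to $\tilde\varphi_a(y)$.
This is smooth in $y$ and commutes with the deck transformations.
So
\[
F=\exp_{\tilde x}^{-1}\circ\,\tilde f_{a,t}\circ\exp_{\tilde x}\colon\calW(\hat\varphi)\to TX
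\]
is an admissible map.
The fiber of $\calW(\hat\varphi)$ over $(a,t)\in A\times S^1$ is $(\tilde X\times\tilde X)/\pi_1(X)$.
There $F$ vanishes transversally along the graph $\{\tilde x=\tilde f_{a,t}(y)\}/\pi_1(X)$.
Hence $F^{-1}(0)$ is the mapping torus of $\varphi$, which is the pullback of $E$ to $A\times S^1$.
Its induced spin structure agrees with the given one over $\{*\}\times S^1$, and therefore everywhere, as $A$ is simply-connected.

Apply Lemma~\ref{zeroset} to $p\colon X\times A\to A$.
By Theorem~\ref{constraint}, the pullback of $\ind(E)$ is $p_!e(\hat\varphi)=p_!(1)$, which is constant.
Since $KSp(B)\to KSp(A\times S^1)$ is injective, the theorem follows.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor2}]
The $\alpha$-invariant of a spin total space $E$ is the image of $\ind(E)$ under the Gysin map of $S^n$.
This map kills constant classes, so $\alpha(E)=0$ by Theorem~\ref{main2}.
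On the other hand, $X\times S^n$ is a spin boundary, so $\alpha((X\times S^n)\#\Sigma)=\alpha(\Sigma)\neq0$.
\end{proof}

\begin{rem}
The same lemmas apply to the $4$-disk.
Let $k\geq1$, and let a smooth $D^4$-bundle over $P^{8k}$, trivial near the boundary, be clutched by compactly supported diffeomorphisms $\psi$ of $\R^4$.
Its Alexander trivialization defines a map $S^4\wedge P^{8k}\to\Top(4)/\OO(4)$.
As in the proof of Corollary~\ref{homeo}, the $e$-invariant of this map is $e(\Psi)$, which is $1$ by Lemma~\ref{compact}.
So the map induced by $\tau_k$ does not arise in this way, and Morlet's map $B\Diff_\partial(D^4)\to\Omega^4_0(\Top(4)/\OO(4))$ is not a weak equivalence.
\end{rem}

\end{document}
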